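\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Sl}{Corollary}[section]
\newtheorem{Zam}{Remark}[section]
\newtheorem{Hyp}{Conjecture}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\z}{\mathfrak z}
\newcommand{\x}{\mathbf x}
\newcommand{\ma}{\mathbf a}
\newcommand{\mb}{\mathbf b}
\newcommand{\mn}{\mathbf u}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{An asymptotic formula in Zaremba's problem\\ for every prime denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z_M(p)$ count the fractions $a/p$ whose partial quotients are all at most $M$. The counting form of Zaremba's conjecture predicts about $p^{2\delta_M-1}$ of them, where $\delta_M$ is the dimension of the corresponding Cantor set. The circle method reaches such counts only after averaging over the denominator. We prove that
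$$Z_M(p)\sim p^{2\delta_M-1}\sim p\exp\Bigl(-\frac{12\log p}{\pi^2M}\Bigr)$$
as $p\to\infty$ through all primes, uniformly for $M\ge\sqrt{\log p}\,\log\log p$. The case of fixed $M$ is not reached.
\end{abstract}

\tableofcontents

\part{Introduction}

\section{Historical background}

For coprime $1\le a<q$ write $a/q=[d_1,\ldots,d_r]$ with $d_r\ge2$. Let $Z_M(q)$ be the number of $a$ for which $\max d_j\le M$.

\begin{Hyp}[Zaremba \cite{Zar}]
There is an $M$ such that $Z_M(q)>0$ for all $q\ge2$.
\end{Hyp}

Let $\delta_M$ be the Hausdorff dimension of the set of irrationals with partial quotients at most $M$. Hensley \cite{Hen92} showed that
\begin{equation}\label{dim}
\delta_M=1-\frac{6}{\pi^2M}+O\Bigl(\frac{\log M}{M^2}\Bigr).
\end{equation}
The average order of $Z_M(q)$ is $q^{2\delta_M-1}$. For $M\ge2$ every large denominator is expected to receive its share, up to local factors (see \cite{Hen96,BK}).

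Much is known on average over $q$. Hensley \cite{Hen91} proved that the proportion of fractions with denominator at most $N$ and all $d_j\le\alpha\log N$ tends to $\exp(-12/(\pi^2\alpha))$. Bourgain and Kontorovich \cite{BK} proved that $Z_{50}(q)>0$ for almost all $q$. Frolenkov and Kan \cite{FK} obtained a positive proportion of $q$ with $M=5$, Huang \cite{Hu} raised that proportion to one, and Kan reached $M=4$ (see \cite{Kan}). These results give no information about a denominator named in advance.

For an individual prime $p$, Korobov \cite{Kor} proved $Z_M(p)>0$ with $M\ll\log p$. Aistleitner, Borda and Hauke \cite{ABH} estimated, for a fixed denominator, how often a partial quotient exceeds $\alpha\log q$. Moshchevitin, Murphy and Shkredov proved the upper bound $Z_M(p)\ll_M p^{2\delta_M-1+\epsilon(1-\delta_M)}$ for $M\ge M(\epsilon)$ \cite{MMS1}, and positivity with $M\ll\log p/\log\log p$ \cite{MMS2}.

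In a recent preprint \cite{Sh2}, Shkredov announces Zaremba's conjecture for primes with a large absolute constant, and the preprint of Zhang \cite{Zh} extends this to all $q$. The counts stated in \cite{Sh2} are the lower bounds
\begin{equation}\label{shk}
\begin{aligned}
Z_{M+2}(p)&\ge p^{2\delta_M-1-o(1)}&&(M\ge C\sqrt{\log p}),\\
Z_{100M}(p)&\ge p^{2\delta_M-1-o(1)}&&(M\ge C),
\end{aligned}
\end{equation}
and the true order of the number of numerators is left there as a problem.

\section{Statement of the main result}

\begin{Th}\label{main}
Let $p$ be a sufficiently large prime and $L=\log p$. For every integer $M$ with $\sqrt L\log L\le M\le L^2$,
\begin{equation}\label{result}
Z_M(p)=p\exp\Bigl(-\frac{12L}{\pi^2M}\Bigr)
\Bigl(1+O\Bigl(\frac{L\log L}{M^2}+\frac{\log^2L}{M}\Bigr)\Bigr).
\end{equation}
The implied constant is absolute.
\end{Th}

The relative error is always $O(1/\log L)$. Using \eqref{dim}, and monotonicity when $M>L^2$, we get the following.

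\begin{Sl}
As $p\to\infty$ through the primes, $Z_M(p)\sim p^{2\delta_M-1}$ uniformly for $M\ge\sqrt{\log p}\,\log\log p$.
\end{Sl}

\begin{Zam}
For $M\asymp\log p$ this is Hensley's limit law with no averaging. The main content is in smaller $M$, where the proportion being counted falls to $\exp(-c\sqrt L/\log L)$. In this range $p^{2\delta_M-2}=p^{-o(1)}$, so bounds of the form \eqref{shk} do not determine that proportion.
\end{Zam}

\begin{Zam}
The theorem falls short of the expected formula for fixed $M$. What is new is the count: mere positivity in our range is contained in the results announced in \cite{Sh2}. Nothing from \cite{Sh2,Zh} is used below.
\end{Zam}

\begin{Zam}
Reading the two halves of the expansion from $a/p$ and $\bar a/p$, and separating them by expansion in $SL_2(\F_p)$, is the method of \cite{MMS1,MMS2}. It leaves the middle of the expansion uncontrolled. We control the middle by multiplying $a$ by products of small primes. Using such a symmetry together with a large deviation bound goes back to Linnik's ergodic method (see \cite{EMV}). The symmetry is used for rational points on horocycles in \cite{ELS}, and averages over many split primes appear in \cite{Kim}. The new step here is the majorant of \S\ref{sift} and its use in \S\ref{middle}.
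\end{Zam}

\section{Notation}

All implied constants are absolute, and $p$ is larger than an absolute constant. We put $L=\log p$ and $c_0=12/\pi^2$. The inverse of $a$ modulo $p$ is $\bar a$. We write $|\cdot|$ for the cardinality of a finite set, the length of an interval, and the measure of a $1$-periodic set in one period.

For $Q\ge1$ the reduced fractions with denominators at most $Q$ cut $\R$ into open intervals, the \emph{Farey arcs of order $Q$}. The denominators $b,d$ of the endpoints of an arc satisfy $b+d>Q$, and its length is $1/(bd)$. A \emph{$Q$-step function} is a $1$-periodic function that is constant on each of these arcs. The operator $\E_Q$ replaces a function by its mean on each arc.

\part{Preparation for the main estimate}

\section{Partial quotients and congruences}

A \emph{solution for} $a\in\F_p^*$ is a pair $(u,v)\in\Z^2$ with $v\equiv au\pmod p$ and $p\nmid u$. Let $\z(a)$ be the least value of $|uv|$ over all solutions. Exchanging $u$ and $v$ shows that $\z(a)=\z(\bar a)$. The next lemma is classical \cite{Kor}.

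\begin{Le}\label{kor}
If $\z(a)\ge p/M$, all partial quotients of $a/p$ are at most $M$. If they are all at most $M$, then $\z(a)\ge p/(M+2)$.
\end{Le}

\begin{proof}
The convergent $x/y$ preceding the partial quotient $d_j$ has $y<p$ and
$$\frac1{d_j+2}<y^2\Bigl|\frac ap-\frac xy\Bigr|\le\frac1{d_j}.$$
The solution $(y,ay-px)$ gives the first claim. A solution with $|uv|<p/(M+2)$ gives a reduced fraction $x/y\ne a/p$ with $y^2|a/p-x/y|<1/(M+2)$. This fraction is a convergent by Legendre's theorem, and the partial quotient after it exceeds $M$.
\end{proof}

\section{Farey arcs and the sifted set}

Let $m$ be a large integer and $x/y$ a reduced fraction. Let $x'/y'<x/y<x''/y''$ be its neighbours among the fractions with denominator at most $y$, and put
$$I_m(x/y)=\Bigl(\frac{mx+x'}{my+y'},\ \frac{mx+x''}{my+y''}\Bigr).$$
Then
\begin{equation}\label{sand}
\Bigl|\xi-\frac xy\Bigr|<\frac1{(m+1)y^2}
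\ \Longrightarrow\ \xi\in I_m(x/y)\ \Longrightarrow\
\Bigl|\xi-\frac xy\Bigr|<\frac1{my^2}.
\end{equation}
The endpoints of $I_m(x/y)$ have denominators at most $(m+1)y$. If $y>Q$, the interval lies in a single Farey arc of order $Q$. Define
$$G_m(V_1,V_2)=\R\setminus\bigcup_{V_1<y\le V_2}\ \bigcup_{(x,y)=1}I_m(x/y),\qquad G_m(V)=G_m(1/2,V).$$

\begin{Le}\label{arc}
Let $\Delta$ be a Farey arc of order $Q$, let $W\ge2$, and let $V_2\ge V_1\ge WQ$. Then, summing over reduced fractions,
$$\sum_{\substack{x/y\in\Delta\\ V_1<y\le V_2}}\frac1{y^2}
=\frac6{\pi^2}|\Delta|\Bigl(\log\frac{V_2}{V_1}+O\Bigl(\frac{\log W}W\Bigr)\Bigr).$$
\end{Le}

\begin{proof}
Let $b\le d$ be the denominators of the endpoints. The reduced fractions in $\Delta$ correspond to the coprime pairs $i,j\ge1$, and have denominators $ib+jd$. Without the coprimality condition, the number of pairs with $ib+jd\le V$ is $V^2/(2bd)+O(V/b)$, and it is zero for $V\le d$. By M\"obius inversion the number of coprime pairs is, for $V\ge d$,
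$$\frac{3V^2}{\pi^2bd}\Bigl(1+O\Bigl(\frac dV\log\frac{2V}d\Bigr)\Bigr).$$
Partial summation gives the lemma.
\end{proof}

\begin{Le}\label{measure}
If $1/2\le V_1\le V_2$ and $\tau=\log(V_2/V_1)$, then
$$|G_m(V_1,V_2)|=\exp\Bigl(-\frac{c_0\tau}m+O\Bigl(\frac{\log m}m+\frac{\tau\log m}{m^2}\Bigr)\Bigr).$$
\end{Le}

\begin{proof}
If $V_2/V_1<m^4$, the measure removed is $O(\log m/m)$ and the claim follows. Otherwise write $V_2/V_1=H^h$ with $h$ a positive integer and $m^4\le H\le m^8$. Put $\omega=c_0\log H/m$.

Let $\nu_j(\xi)$ count the intervals $I_m(x/y)$ that contain $\xi$ and have $V_1H^{j-1}<y\le V_1H^j$. Put $q_i=(m+1)V_1H^i$, so that $\nu_1,\ldots,\nu_i$ are $q_i$-step functions. By \eqref{sand} and Lemma \ref{arc},
\begin{equation}\label{first}
\E_{q_i}\nu_j=\omega(1+O(1/m))\qquad(j\ge i+2).
\end{equation}

Next we bound overlaps. Suppose that $I_m(x/y)$ meets $I_m(x_1/y_1)$, where the fractions are distinct and $y\le y_1\le H^2y$. Then
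$$\frac1{yy_1}\le\Bigl|\frac xy-\frac{x_1}{y_1}\Bigr|<\frac2{my^2},$$
so $y_1>my/2$. Fractions with $V<y_1\le2V$ are $1/(4V^2)$-separated. Hence such a range contributes $O(V^2/(my^2))$ intervals, of total length $O(1/(m^2y^2))$. Over all dyadic ranges the total length is $O(\omega|I_m(x/y)|)$. For $j\ge3$ and $\nu=\nu_{j-1}+\nu_j$ it follows from this and \eqref{first} that
\begin{equation}\label{second}
\E_{q_{j-3}}\bigl(\nu(\nu-1)\bigr)\ll\omega^2.
\end{equation}

Let $g_j$ be the measure of $\{\nu_1=\dots=\nu_j=0\}$. Then $g_0=1$ and $g_1,g_2=1-O(\omega)$. The indicator of $\{\nu_{j-1}=0,\ \nu_j\ge1\}$ lies between $\nu_j-\nu(\nu-1)$ and $\nu_j$. Integrating it over $\{\nu_1=\dots=\nu_{j-2}=0\}$ and using \eqref{first} and \eqref{second}, we get
$$g_{j-1}-g_j=\omega g_{j-2}+O(\omega^2g_{j-3})\qquad(j\ge3).$$
Induction gives $g_j\ge g_{j-1}/2$. The recurrence then gives $g_j/g_{j-1}=1-O(\omega)$, and therefore $g_j/g_{j-1}=1-\omega+O(\omega^2)$ for $j\ge3$. Thus $\log g_h=-h\omega+O(\omega+h\omega^2)$. Since $h\omega=c_0\tau/m$, the lemma follows.
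\end{proof}

\section{The plan of the proof}

Take $Y$ a little smaller than $\sqrt p$ and put
\begin{equation}\label{defE}
E=\{a\in\F_p^*:\ a/p\in G_m(Y),\ \bar a/p\in G_m(Y)\}.
\end{equation}
The two conditions are nearly independent, so $|E|$ is close to the main term of \eqref{result}. An element of $E$ can still have a large partial quotient in the middle of its expansion. Numerators with this defect are rare in $\F_p^*$, but they can far outnumber $E$. We must show that they are rare \emph{inside} $E$.

To do so, we replace $a$ by $ta$, where $t$ runs over the divisors of a squarefree number $D$. The multipliers $t$ for which $ta$ has a defect at a given place form a set $S$. After a slight enlargement, $S$ takes only $D^{O(1)}$ values. For each fixed $S$ we show that the proportion of $t\in S$ with $ta\in E$ is at most a constant times the density of $E$. The exceptional $a$ are so few that we can add them up over all $S$.

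The points $(a/p,\bar a/p)$ are known to be equidistributed at the scale we need only against products $f(\xi)h(\zeta)$. We therefore detect the exceptions by a polynomial of low degree in the indicator of $S$. It expands into such products with a small sum of coefficients.

\section{Parameters and their properties}\label{par}

We need the following consequence of the Bourgain--Gamburd method. It is \cite[Theorem 3]{Sh1} with $\delta=1/2$ and the map $x\mapsto-1/x$; the general statement is reproduced in \cite[\S2]{MMS2}.

\begin{Th}[Shkredov]\label{BG}
There are absolute constants $c>0$ and $0<\kappa\le1$ with the following property. Let $N\le p^c$ be a sufficiently large integer, let $\Sigma\subseteq\{1,\ldots,N\}^2$ have $|\Sigma|\ge N^{3/2}$, and let $A,B\subseteq\F_p$. Then the equation
$$(a+\alpha)(b+\beta)=-1,\qquad a\in A,\ b\in B,\ (\alpha,\beta)\in\Sigma,$$
has $|\Sigma||A||B|/p+O(\sqrt{|A||B|}\,|\Sigma|^{1-\kappa})$ solutions.
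\end{Th}

From now on $m$ is an integer with $\frac12\sqrt L\log L\le m\le2L^2$. Put
$$\rho=e^{-c_0L/m},\qquad n=\lceil100(L/m+\log L)\rceil,\qquad\eta=e^{-n/20},$$
$$\varepsilon=\frac{L\log L}{m^2}+\frac{\log^2L}m.$$
Let $D$ be the product of the first $n$ primes above $256$, and let $T$ be the set of positive divisors of $D$. Put
$$k=\Bigl\lceil\frac{150\log D}n\Bigr\rceil,\qquad N=D^{\lceil42/\kappa\rceil},\qquad Y_i=D^{20i},\qquad Q_i=D^2Y_i.$$
Let $J$ be the largest integer with $Q_J\le\sqrt p/N$. We take $Y=Y_J$ in \eqref{defE}.

Chebyshev's estimate gives $5n\le\log D\ll n\log n\ll\sqrt L$. Hence $D$ and $N$ are $p^{o(1)}$, while $D\ge L^{500}$ is far larger than $m$. The definitions also give
\begin{gather}
\log Y=L/2+O(\log D),\qquad\frac{\log D}m\ll\varepsilon,\qquad D^{-1}\le\eta\le\rho L^{-5},\label{p1}\\
k\ll\log L,\qquad k\log D\ll(L/m+\log L)\log^2L\ll m.\label{p2}
\end{gather}
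The lower bound on $m$ is chosen to ensure \eqref{p2}. Finally, $J\le L\le e^{n/100}$ and $150\log D\le nk\le151\log D$, so
\begin{equation}\label{p3}
J\eta^{-2}\le e^{0.11n},\qquad(J\eta^{-2})^k\le D^{17},\qquad e^{-nk/6}\le D^{-25}.
\end{equation}

\section{Lattices with a marked sublattice}

For squarefree $e$ let $X_e$ be the space of pairs $(\Lambda,\Lambda')$, where $\Lambda\subset\R^2$ is a lattice of covolume one and $\Lambda'$ is a sublattice of index $e$. The group $SL_2(\R)$ acts on row vectors from the right. It acts transitively on $X_e\simeq\Gamma_0(e)\backslash SL_2(\R)$, which carries an invariant probability measure $\mu_e$. We identify $X_1$ with the space of lattices. Put
$$\mn(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\ma(R)=\begin{pmatrix}1/R&0\\0&R\end{pmatrix},$$
$$\mathcal B=\Bigl\{\begin{pmatrix}\alpha&0\\\beta&1/\alpha\end{pmatrix}:\ 1\le\alpha\le2,\ |\beta|\le1\Bigr\}.$$
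We give $\mathcal B$ the probability measure $d\mb=\frac12\,d\alpha\,d\beta$. Let $\Omega(R)$ be the set of elements of $SL_2(\R)$ of operator norm at most $R$. For $R\ge2$ its Haar measure is $\asymp R^2$. For real $\xi$ put
$$\Lambda(\xi)=\{(y,y\xi-x):\ x,y\in\Z\}.$$

We use three standard facts.
\begin{enumerate}
\item[(A)] Let $\mathsf H_eF(\Lambda)$ be the mean of $F(e^{-1/2}\Lambda')$ over the sublattices $\Lambda'$ of index $e$. Then $\mathsf H_e=\prod_{\ell\mid e}\mathsf H_\ell$, the product being over primes. On the functions of mean zero in $L^2(X_1)$ one has $\|\mathsf H_\ell\|\le2\ell^{-1/4}$. This follows from the known bounds towards the Ramanujan conjecture; see \cite{COU}.
\item[(B)] On the functions of mean zero in $L^2(X_e)$, averaging over $\Omega(R)$ has norm $O(R^{-1/3})$, uniformly in $e$ and $R\ge2$. This follows from Selberg's bound $\lambda_1\ge3/16$ \cite{Sel}, since $\Omega(R)$ is invariant under rotations on both sides.
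\item[(C)] For $\xi$ uniform in $[0,1]$, the distribution of $\Lambda(\xi)\ma(R)$ tends to $\mu_1$ as $R\to\infty$ \cite{Sar}.
\end{enumerate}

For $(\Lambda,\Lambda')\in X_D$ and $t\in T$, the lattice $\Lambda_t=\Lambda'+t\Lambda$ has index $t$ in $\Lambda$. Define the equivariant map $\pi_t:X_D\to X_1$ by $\pi_t(\Lambda,\Lambda')=t^{-1/2}\Lambda_t$. Let $\x(\xi)\in X_D$ be $\Lambda(\xi)$ together with its sublattice $\{D\mid y\}$. Then $\x(\xi+1)=\x(\xi)$, $\x(\xi+s)=\x(\xi)\mn(s)$, and
\begin{equation}\label{pit}
\pi_t\x(\xi)=\{(t^{1/2}y,\ t^{-1/2}(yt\xi-x)):\ x,y\in\Z\}.
\end{equation}

\begin{Le}\label{var}
If $F:X_1\to[-1,1]$ has mean zero and $S\subseteq T$, then
$$\int\Bigl(\frac1{|T|}\sum_{t\in S}F\circ\pi_t\Bigr)^2d\mu_D\le(3/4)^n.$$
\end{Le}

\begin{proof}
For $t,t'\in T$ put $t_1=t/(t,t')$ and $e=tt'/(t,t')^2$. One checks prime by prime that $t_1\Lambda_{t'}$ is a sublattice of index $e$ in $\Lambda_t$. The map $X_D\to X_e$ sending $(\Lambda,\Lambda')$ to $t^{-1/2}(\Lambda_t,t_1\Lambda_{t'})$ is equivariant, so it carries $\mu_D$ to $\mu_e$. Also $(et)^{-1/2}t_1=t'^{-1/2}$. Therefore
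$$\int(F\circ\pi_t)(F\circ\pi_{t'})\,d\mu_D=\langle F,\mathsf H_eF\rangle.$$
All primes dividing $D$ exceed $256$, so by (A) this is at most $\prod_{\ell\mid e}\frac12$. The mean of that product over $T\times T$ is $(3/4)^n$.
\end{proof}

The next lemma is a version of Margulis's thickening argument.

\begin{Le}\label{dom}
Let $\Delta$ be a Farey arc of order $Q$, both of whose endpoints have denominators greater than $Q/D^2$. For every Borel function $\Phi:X_D\to[0,1]$,
$$\frac1{|\Delta|}\int_\Delta\int_{\mathcal B}\Phi\bigl(\x(\xi)\ma(D^{18}Q)\mb\bigr)\,d\mb\,d\xi\ll\int\Phi\,d\mu_D+D^{-1}.$$
\end{Le}

\begin{proof}
Let $\xi_0$ be the left endpoint, with denominator $b$, and let $d$ be the other denominator. Put $\x_0=\x(\xi_0)\ma(\sqrt{bd})$ and $R=D^{18}Q/\sqrt{bd}\ge D^{18}$. The larger lattice of the pair $\x_0$ has the basis
$$(\sqrt{b/d},\,0),\qquad(\sqrt{d/b},\,-\sqrt{d/b}),$$
whose entries are at most $D$ in absolute value.

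The quantity to be bounded is the mean of $\Phi(\x_0\mn(s)\ma(R)\mb)$ over $0<s<1$ and $\mb\in\mathcal B$. We have $\mn(s)\ma(R)\mb=\ma(R)\mn(R^2s)\mb$. Hence Haar measure on the set of these matrices is $\asymp R^2\,ds\,d\mb$. The set lies in $\Omega(6R)$, and so in $h\,\Omega(12R)$ for every $h\in\Omega(2)$.

Let $\mathsf A$ denote averaging over $\Omega(12R)$. Our quantity is then $O(\mathsf A\Phi(\x_0h))$ for every $h\in\Omega(2)$. It is therefore $O(\langle\mathsf A\Phi,\varphi\rangle)$, where $\varphi$ is the density, with respect to $\mu_D$, of $\x_0h$ for $h$ uniform in $\Omega(2)$.

An element of $\Omega(4)$ fixing $\x_0$ is given, in the above basis, by an integer matrix with entries $O(D^2)$. So the map $h\mapsto\x_0h$ is at most $O(D^8)$-to-one. The Haar volume of $X_D$ is $O(D^2)$. It follows that $\varphi\ll D^{10}$ and $\|\varphi\|_2\ll D^5$. By (B),
$$\langle\mathsf A\Phi,\varphi\rangle\le\int\Phi\,d\mu_D+O(D^5R^{-1/3}),$$
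and $D^5R^{-1/3}\le D^{-1}$.
\end{proof}

\part{Estimates for the middle of the expansion}

\section{Sifting many multiples at once}\label{sift}

Let $\chi_i$ be the indicator of $G_m(Y_i)$. For $t\in T$ the function $\xi\mapsto\chi_i(t\xi)$ is a $Q_i$-step function, because $t(m+1)\le D^2$. For $S\subseteq T$ put
$$\sigma_i(S,\xi)=\frac1{|T|}\sum_{t\in S}\chi_i(t\xi).$$
This is non-increasing in $i$ and at most $|S|/|T|$. Throughout this section $\xi$ is not a fraction with denominator at most $Q_J$.

\begin{Th}\label{major}
There are $Q_J$-step functions $\psi_{\mathbf t}$, indexed by $\mathbf t\in T^{2k}$, with $|\psi_{\mathbf t}|\le D^{17}|T|^{-2k}$, such that for every $S\subseteq T$ the function
$$\Psi(S,\xi)=\sum_{\mathbf t\in S^{2k}}\psi_{\mathbf t}(\xi)$$
has the following properties:
\begin{enumerate}
\item[(i)] $\Psi(S,\xi)\ge0$ and $\int_0^1\Psi(S,\xi)\,d\xi\le D^{-25}$;
\item[(ii)] if $\Psi(S,\xi)<1$, then $\sigma_J(S,\xi)\ll\sqrt\rho\,|S|/|T|+k\eta$.
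\end{enumerate}
\end{Th}

We need two lemmas. For $0\le i\le j\le J$ let $F_{ij}$ be the indicator of the lattices in $X_1$ that have no primitive vector $(y,z)$ with
\begin{equation}\label{region}
D<y\le\frac{Y_j}{2Y_{i+1}},\qquad y|z|<\frac1{m+2}.
\end{equation}
Put $w_{ij}=\int F_{ij}\,d\mu_1\le1$. If $j\le i+1$, the region is empty and $w_{ij}=1$.

\begin{Le}\label{F}
\textup{(a)} For $t\in T$ and $\mb\in\mathcal B$,
$$\chi_j(t\xi)\le F_{ij}\bigl(\pi_t(\x(\xi)\ma(Y_{i+1})\mb)\bigr).$$
\textup{(b)} With $\tau=\log(Y_j/Y_i)$,
$$w_{ij}\le\exp\Bigl(-\frac{c_0\tau}m+O\Bigl(\frac{\log D}m+\frac{\tau\log m}{m^2}\Bigr)\Bigr).$$
\end{Le}

\begin{proof}
(a) Suppose the right side vanishes. By \eqref{pit} there are coprime $x_0,y_0$ such that, with
$$y=\frac{t^{1/2}y_0}{Y_{i+1}},\qquad z=\frac{Y_{i+1}(y_0t\xi-x_0)}{t^{1/2}},$$
the vector $(y',z')=(\alpha y+\beta z,\ z/\alpha)$ satisfies \eqref{region}. Then
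$$|\alpha y-y'|\le2|z'|\le y'D^{-2}.$$
Hence $0<y\le2y'$, which gives $1\le y_0\le Y_j$. Moreover
$$y_0|y_0t\xi-x_0|=\alpha y|z'|<\frac{1+D^{-2}}{m+2}\le\frac1{m+1}.$$
By \eqref{sand}, $t\xi\in I_m(x_0/y_0)$, so $\chi_j(t\xi)=0$.

(b) For $j\le i+1$ we have $\tau\ll\log D$, and the claim is trivial. Otherwise put $V=Y_j/(2Y_{i+1})$. The region \eqref{region} is bounded and its boundary has area zero, so $F_{ij}$ is continuous $\mu_1$-almost everywhere. If $F_{ij}(\Lambda(\xi)\ma(R))=1$, then $\xi\in G_{m+2}(DR,VR)$ by \eqref{sand}. Thus (C) gives
$$w_{ij}\le\limsup_{R\to\infty}|G_{m+2}(DR,VR)|.$$
Now apply Lemma \ref{measure}, noting that $\log(V/D)=\tau+O(\log D)$.
\end{proof}

For $i<j$ call the pair $(i,j)$ \emph{excessive} at $(S,\xi)$ if
$$\sigma_j(S,\xi)>w_{ij}\sigma_i(S,\xi)+\eta.$$
To detect this, define
\begin{gather*}
f_{ij,t}(\xi,\mb)=\chi_i(t\xi)\Bigl(F_{ij}\bigl(\pi_t(\x(\xi)\ma(Y_{i+1})\mb)\bigr)-w_{ij}\Bigr),\\
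P_{ij}(S,\cdot)=\E_{Q_j}\int_{\mathcal B}\Bigl(\frac1{|T|}\sum_{t\in S}f_{ij,t}(\cdot,\mb)\Bigr)^2d\mb.
\end{gather*}
Expanding the square, we see that $|T|^2P_{ij}(S,\cdot)$ is a sum over $(t,t')\in S^2$ of $Q_j$-step functions. These functions are bounded by $1$ and do not depend on $S$.

\begin{Le}\label{P}
\textup{(a)} If $(i,j)$ is excessive at $(S,\xi)$, then $P_{ij}(S,\xi)\ge\eta^2$.

\textup{(b)} On every Farey arc of order $Q_i$ one has $\E_{Q_i}P_{ij}(S,\cdot)\ll(3/4)^n$.
\end{Le}

\begin{proof}
(a) By Lemma \ref{F}(a) and the inequality $\chi_j\le\chi_i$, for every $\mb$,
$$\frac1{|T|}\sum_{t\in S}f_{ij,t}(\xi,\mb)\ge\sigma_j(S,\xi)-w_{ij}\sigma_i(S,\xi).$$
The right side is a $Q_j$-step function. It therefore exceeds $\eta$ on the whole arc of order $Q_j$ that contains $\xi$.

(b) Let $\Delta$ be an arc of order $Q_i$. The set $S'=\{t\in S:\chi_i(t\xi)=1\}$ is the same for all $\xi\in\Delta$. Also $\E_{Q_i}\E_{Q_j}=\E_{Q_i}$.

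Suppose first that an endpoint $x/b$ of $\Delta$ has $b\le Y_i$. The other denominator exceeds $Q_i/2$, so for $\xi\in\Delta$ and $t\in T$,
$$\Bigl|t\xi-\frac{tx}b\Bigr|<\frac{2D}{bQ_i}\le\frac2{Db^2}\le\frac1{(m+1)b^2}.$$
The reduced denominator of $tx/b$ is at most $b$. Hence $S'$ is empty by \eqref{sand}, and the mean over $\Delta$ is zero.

Otherwise both denominators exceed $Q_i/D^2$. Since $Y_{i+1}=D^{18}Q_i$, Lemma \ref{dom} applies with
$$\Phi=\Bigl(\frac1{|T|}\sum_{t\in S'}(F_{ij}-w_{ij})\circ\pi_t\Bigr)^2.$$
Together with Lemma \ref{var} it gives the bound $O((3/4)^n+D^{-1})=O((3/4)^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{major}]
Put
$$\Psi(S,\xi)=\eta^{-2k}\sum_{0=i_0<i_1<\dots<i_k\le J}\ \prod_{r=1}^kP_{i_{r-1}i_r}(S,\xi).$$
This is non-negative. The sum has at most $J^k$ terms, so by \eqref{p3} it has an expansion of the required form.

The factor $P_{i_{r-1}i_r}$ is a $Q_{i_r}$-step function. We may therefore integrate the factors one at a time, starting from the last, by Lemma \ref{P}(b). For an absolute constant $C$ this gives
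$$\int_0^1\Psi(S,\xi)\,d\xi\le\bigl(CJ\eta^{-2}(3/4)^n\bigr)^k\le e^{-nk/6}\le D^{-25}.$$
Here we used \eqref{p3} and $\log(4/3)-0.11>1/6$. This proves (i).

For (ii), put $i_0=0$. As long as it exists, let $i_r$ be the least $j\in(i_{r-1},J]$ for which $(i_{r-1},j)$ is excessive. If this process made $k$ steps, Lemma \ref{P}(a) would give $\Psi(S,\xi)\ge1$. So it stops at some $i_h$ with $h<k$. Writing $\sigma_i=\sigma_i(S,\xi)$, we have by minimality
\begin{gather*}
\sigma_{i_r}\le\sigma_{i_r-1}\le w_{i_{r-1},\,i_r-1}\,\sigma_{i_{r-1}}+\eta\qquad(1\le r\le h),\\
\sigma_J\le w_{i_h,J}\,\sigma_{i_h}+\eta.
\end{gather*}
Hence $\sigma_J\le w\,|S|/|T|+k\eta$, where $w$ is the product of these $h+1\le k$ weights. The corresponding values of $\tau$ add up to $\log Y-20h\log D$. By Lemma \ref{F}(b), \eqref{p1} and \eqref{p2},
$$w\le\exp\Bigl(-\frac{c_0L}{2m}+O\Bigl(\frac{k\log D}m+\frac{L\log m}{m^2}\Bigr)\Bigr)\ll\sqrt\rho.\qedhere$$
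\end{proof}

\section{Replacing sums by integrals}

For $a\in\F_p^*$ the fraction $a/p$ has denominator $p>Q_J$. It therefore lies inside a Farey arc of order $Q_J$.

\begin{Le}\label{transfer}
Let $f,h$ be $Q_J$-step functions with values in $[-1,1]$, and let $e\in\{1,D\}$. Then
$$\frac1p\sum_{a\in\F_p^*}f\Bigl(\frac ap\Bigr)h\Bigl(\frac{\overline{ea}}p\Bigr)=\int_0^1f\int_0^1h+O(D^{-42}).$$
\end{Le}

\begin{proof}
Separate the positive and negative parts and integrate over level sets. This reduces the claim to the case where $f$ and $h$ are indicators of unions of arcs. Put
$$A=\{a:f(a/p)=1\},\qquad B=\{b:h(-\bar eb/p)=1\}.$$
The sum in the lemma is the number $\mathcal N$ of pairs $(a,b)\in A\times B$ with $ab=-1$.

One period contains $O(Q_J^2)$ arcs. Hence
$$|A|=p\int_0^1f+O(Q_J^2),\qquad|B|=p\int_0^1h+O(Q_J^2).$$
Let $\Sigma=\{(\alpha,\beta)\in\{1,\ldots,N\}^2:\ e\mid\beta\}$, so that $|\Sigma|=N^2/e\ge N^{3/2}$. For $(\alpha,\beta)\in\Sig$, shifting $A$ by $\alpha$ or $B$ by $\beta$ moves the argument of $f$ or $h$ by at most $N/p$ modulo $1$. It therefore changes the set in $O(NQ_J^2)=O(p/N)$ elements. Thus each $(\alpha,\beta)\in\Sigma$ contributes $\mathcal N+O(p/N)$ solutions in Theorem \ref{BG}. That theorem gives
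$$\mathcal N=\frac{|A||B|}p+O(pN^{-\kappa}),$$
and $N^{-\kappa}\le D^{-42}$.
\end{proof}

\begin{Sl}\label{sizeE}
One has $|E|=p\rho\,(1+O(\varepsilon))$.
\end{Sl}

\begin{proof}
Lemma \ref{transfer} with $e=1$ and $f=h=\chi_J$ gives $|E|=p|G_m(Y)|^2+O(pD^{-42})$. Now use Lemma \ref{measure} and \eqref{p1}.
\end{proof}

\section{Large partial quotients in the middle}\label{middle}

Fix $U$ with $Y\le U\le p/Y$. For $\theta\in\{2,4\}$ let $B_\theta(U)$ be the set of $a\in\F_p^*$ that have a solution $(u,v)$ with
$$|u|\le\theta U,\qquad|v|\le\frac{\theta p}{mU}.$$
A solution determines $a$, and both its coordinates are non-zero. Hence
\begin{equation}\label{sizeB}
|B_\theta(U)|\le2\theta^2p/m.
\end{equation}
Put $S_\theta(a)=\{t\in T:\ ta\in B_\theta(U)\}$.

\begin{Le}\label{classes}
Apart from at most $2pD^{-2}$ elements, $\F_p^*$ can be divided into at most $D^{23}$ classes so that $S_2(a)\subseteq S_4(a')$ whenever $a$ and $a'$ lie in the same class.
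\end{Le}

\begin{proof}
Attach to $a$ the lattice of covolume one
$$\mathcal L_a=\{(u/U,\ vU/p):\ u,v\in\Z,\ v\equiv au\ (\mathrm{mod}\ p)\}.$$
Discard $a$ if $\mathcal L_a$ has a non-zero vector of sup norm at most $1/D$. Such a vector has $|u|,|v|<p$, so it comes from a solution. Counting the possible pairs $(u,v)$ shows that at most $2pD^{-2}$ elements are discarded.

For each remaining $a$, a reduced basis of $\mathcal L_a$ forms the rows of a matrix $g_a$. The entries of $g_a$ and of $g_a^{-1}$ are $O(D)$. Classify $a$ by the four entries of $g_a$, rounded to multiples of $D^{-4}$, and by the residues modulo $D$ of the integers $u$ belonging to the two basis vectors. The number of classes is $O(D^{22})$, which is at most $D^{23}$.

Let $a,a'$ lie in one class and let $t\in S_2(a)$. Then $\mathcal L_a$ contains a non-zero vector $(u/U,vU/p)=\mathbf ng_a$, with $\mathbf n\in\Z^2$, such that
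$$t\mid u,\qquad|u/U|\le2t,\qquad|vU/p|\le2/m.$$
The coordinates of $\mathbf n$ are $O(D^2)$. So $\mathbf ng_{a'}=(u'/U,v'U/p)$ is a non-zero vector within $O(D^{-2})$ of $\mathbf ng_a$, and $u'\equiv u\pmod D$. It follows that $t\mid u'$ and
$$|u'/t|\le4U<p,\qquad|v'|\le\frac{4p}{mU}<p.$$
Thus $(u'/t,v')$ is a solution for $ta'$, and $t\in S_4(a')$.
\end{proof}

\begin{Th}\label{window}
Uniformly for $Y\le U\le p/Y$,
$$|E\cap B_2(U)|\ll\frac{p\rho}m.$$
\end{Th}

\begin{proof}
Multiplication by any $t\in T$ permutes $\F_p^*$. Therefore
\begin{equation}\label{avg}
|E\cap B_2(U)|=\sum_{a\in\F_p^*}\lambda(a),\qquad
\lambda(a)=\frac{|\{t\in S_2(a):\ ta\in E\}|}{|T|}\le1.
\end{equation}
Put $\xi_a=a/p$ and $\zeta_a=\overline{Da}/p$. Since $\overline{ta}\equiv(D/t)\overline{Da}\pmod p$, we have
\begin{equation}\label{memb}
ta\in E\quad\Longleftrightarrow\quad\chi_J(t\xi_a)=\chi_J\bigl((D/t)\zeta_a\bigr)=1.
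\end{equation}

For a class $\mathcal C$ of Lemma \ref{classes} let $S=\bigcup_{a\in\mathcal C}S_2(a)$. Then $S_2(a)\subseteq S\subseteq S_4(a)$ for every $a\in\mathcal C$. Define
$$S^*(\xi)=\{D/t:\ t\in S,\ \chi_J(t\xi)=1\},$$
$$\Theta_{\mathcal C}(\xi,\zeta)=\Psi(S,\xi)+\Psi(S^*(\xi),\zeta)\ge0.$$
For $a\in\mathcal C$, \eqref{memb} and the definition of $S^*$ give
$$\lambda(a)\le\sigma_J(S^*(\xi_a),\zeta_a),\qquad\frac{|S^*(\xi_a)|}{|T|}=\sigma_J(S,\xi_a).$$
If $\Theta_{\mathcal C}(\xi_a,\zeta_a)<1$, we apply Theorem \ref{major}(ii) to both of these quantities. Otherwise we use $\lambda(a)\le1$. In either case
\begin{equation}\label{point}
\lambda(a)\ll\rho\,\frac{|S_4(a)|}{|T|}+k\eta+\Theta_{\mathcal C}(\xi_a,\zeta_a)\qquad(a\in\mathcal C).
\end{equation}

The last term is non-negative, so we may sum it over all $a\in\F_p^*$ instead of over $\mathcal C$. We have
$$\Theta_{\mathcal C}(\xi,\zeta)=\sum_{\mathbf t\in S^{2k}}\Bigl(\psi_{\mathbf t}(\xi)+\psi_{(D/t_1,\ldots,D/t_{2k})}(\zeta)\prod_{l=1}^{2k}\chi_J(t_l\xi)\Bigr).$$
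This is a linear combination of products $f(\xi)h(\zeta)$ of $Q_J$-step functions bounded by $1$. The absolute values of its coefficients add up to at most $2D^{17}$. Theorem \ref{major}(i) holds for every subset of $T$, so the integral of $\Theta_{\mathcal C}$ over the unit square is at most $2D^{-25}$. Lemma \ref{transfer} with $e=D$ now gives
\begin{equation}\label{theta}
\frac1p\sum_{a\in\F_p^*}\Theta_{\mathcal C}(\xi_a,\zeta_a)\ll D^{-25}+D^{17}D^{-42}\ll D^{-25}.
\end{equation}

Insert \eqref{point} into \eqref{avg}, and use \eqref{theta} for each of the at most $D^{23}$ classes. The discarded $a$ contribute at most $2pD^{-2}$. Since $\sum_a|S_4(a)|/|T|=|B_4(U)|$, we obtain
$$|E\cap B_2(U)|\ll\rho\,|B_4(U)|+pk\eta+pD^{-2}.$$
By \eqref{sizeB}, \eqref{p1}, \eqref{p2} and $m\le2L^2$, each term is $O(p\rho/m)$.
\end{proof}

\section{The proof of Theorem \ref{main}}

For the upper bound take $m=M+2$. Suppose that all partial quotients of $a/p$ are at most $M$. Then $\z(a)=\z(\bar a)\ge p/m$ by Lemma \ref{kor}. If $a/p$ lay in some $I_m(x/y)$ with $y\le Y$, the solution $(y,ay-px)$ would contradict this, by \eqref{sand}. The same applies to $\bar a/p$. Hence $a\in E$, and Corollary \ref{sizeE} gives
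\begin{equation}\label{upper}
Z_M(p)\le p\rho\,(1+O(\varepsilon)).
\end{equation}

For the lower bound take $m=M-1$. Suppose that $a\in E$ and that some partial quotient of $a/p$ exceeds $M$. By Lemma \ref{kor} there is a solution $(u,v)$ with $|uv|<p/(m+1)$. If $|u|\le Y$, then $a/p$ lies within $1/((m+1)u^2)$ of a fraction whose reduced denominator is at most $|u|$. By \eqref{sand} this contradicts $a/p\in G_m(Y)$. The same argument for $\bar a$ shows that $|v|>Y$.

Consequently $Y<|u|<p/Y$. Choose $U=2^jY$, $j\ge0$, with $U<|u|\le2U$. Then $|v|<p/(mU)$, so $a\in B_2(U)$. By \eqref{p1} there are $O(\log D)$ possible values of $U$. Theorem \ref{window} and Corollary \ref{sizeE} now yield
\begin{equation}\label{lower}
Z_M(p)\ge|E|-O\Bigl(p\rho\,\frac{\log D}m\Bigr)=p\rho\,(1+O(\varepsilon)).
\end{equation}

For both choices of $m$,
$$\rho=\exp\Bigl(-\frac{12L}{\pi^2M}\Bigr)\Bigl(1+O\Bigl(\frac L{M^2}\Bigr)\Bigr),\qquad
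\varepsilon\ll\frac{L\log L}{M^2}+\frac{\log^2L}M.$$
Thus \eqref{upper} and \eqref{lower} give \eqref{result}. \qed

\end{document}
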